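\documentclass[aps,prx,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Enuc}{E_{\mathrm{nuc}}}
\newcommand{\EFCI}{E_{\mathrm{FCI}}}

\begin{document}

\title{Size- and basis-uniform sum-of-squares lower bound certificates for electronic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sum-of-squares (SOS) hierarchy writes an electronic Hamiltonian as a non-negative operator plus a constant that bounds the ground-state energy from below. The bound is exact once the degree $p$ of the generators reaches the electron number $\eta$. We prove that at every level it lies at most $C\eta\,p^{-1/11}$ below the exact continuum energy, for every neutral molecule and in every finite orbital basis. The constant depends only on the largest nuclear charge and the smallest internuclear distance. No spectral gap or weak correlation is assumed. Up to the basis-set error, any prescribed frustration per electron is therefore reached at a degree independent of system size and basis size. The same rate holds for the $p$-positivity hierarchy of reduced density matrix theory. For $p<\eta$ the certificate is a global SOS, with a chemical potential as the only symmetry shift. We also show that the spin-free SOS bound diverges in the complete-basis limit, and that the basis-set error cannot be removed from our estimate.
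\end{abstract}

\maketitle

\section{Introduction}

The cost of simulating a molecule depends on how its Hamiltonian is written. One useful form is
\begin{align}\label{eq:sos}
H-E_{\mathrm{SOS}}=\sum_\alpha O_\alpha^\dagger O_\alpha ,
\end{align}
where the generators $O_\alpha$ are polynomials of degree at most $p$ in fermionic ladder operators. The distance from $E_{\mathrm{SOS}}$ to the ground-state energy is called the SOS gap. It is the error of the lower bound, it measures the frustration of the representation, and its square root enters the query cost of spectral amplification~\cite{Low,King}. In this work we bound this gap for the Coulomb Hamiltonian as a function of $p$, uniformly in the size of the molecule and of the basis.

Our starting point is the framework of Rubin, Low, and DePrince~\cite{RLD}. Using the weighted SOS ansatz~\cite{HM,PNA}, they identified symmetry-constrained certificates with the dual of the variational two-particle reduced density matrix (v2RDM) method, whose higher levels are the $p$-positivity conditions~\cite{ME}. They constructed rank-2 and spin-free programs and gave numerical evidence that the resulting representations are nearly frustration free. The hierarchy is exact when $p$ reaches the electron number $\eta$. This leaves open whether the degree needed for a given accuracy per electron must grow with the molecule. The question is not settled by small examples, because the rank-2 method is not size extensive~\cite{NY,NakataRep}.

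The existing guarantees for Coulomb systems concern fixed low levels. Bach, Kn\"orr, and Menge~\cite{BKM} showed that the rank-2 bound agrees with the Hartree--Fock energy up to $o(Z^{5/3})$ for large nuclear charge $Z$. Nakata~\cite{NakataUEG} proved that, with the $T_2'$ condition added, the error per electron of the high-density electron gas is bounded uniformly in system and basis size. Dutkiewicz \emph{et al.}~\cite{Dut} gave an analytic plane-wave certificate with gap $O(\eta/\Delta)$ at grid spacing $\Delta$, and Bao \emph{et al.}~\cite{Bao} reduced the spin-free program to a convex quadratic problem. None of these results makes the error per electron arbitrarily small for molecules. Convergence rates in the level are known for the Pauli algebra~\cite{KLM,ABRB}, but they depend on the number of qubits. Cluster bounds converge uniformly for short-range lattice models~\cite{Anderson,LinLindsey}. That argument uses a finite range and finitely many orbitals per site, and the continuum Coulomb problem has neither.

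We prove that the level-$p$ bound is at most $C\eta\,p^{-1/11}$ below the exact energy. To our knowledge this is the first proof that the hierarchy converges for molecules uniformly in system size. The proof rounds a solution of the v2RDM program to a true quantum state. We cut space into cells with the Graf--Schenker inequality~\cite{GS}, applied to the indirect Coulomb energy as in the work of Lewin, Lieb, and Seiringer~\cite{LLS}. This step needs only rank-2 positivity. The new step is to smooth the solution so that each cell sees at most $p/2$ orbitals, on which $p$-positivity is the same as true positivity. The cell states are then joined by a quasi-free channel~\cite{Evans}, chosen to restore the smoothed density exactly. This keeps the long-range part of the energy under control.

The paper is organized as follows. Section~\ref{sec:dual} defines the hierarchy, states the theorem, and collects the consequences of rank-2 positivity. Section~\ref{sec:round} carries out the rounding, with supporting estimates proved in the appendices. Section~\ref{sec:examples} gives two examples which show what cannot be strengthened.

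\section{The SOS Dual of the Coulomb Hamiltonian}\label{sec:dual}

We use atomic units. There are $M$ nuclei with integer charges $1\le Z_a\le Z$ at positions satisfying $|R_a-R_b|\ge d$, and $\eta=\sum_aZ_a$ electrons. Throughout, $C$ denotes constants that depend only on $Z$ and $d$. With $w(x)=1/|x|$ and $v(x)=\sum_aZ_aw(x-R_a)$, the $n$-electron Hamiltonian is
\begin{align}
H=\sum_{i=1}^n\Big(-\tfrac12\nabla_i^2-v(x_i)\Big)+\sum_{i<j}w(x_i-x_j)+\Enuc,\qquad
\Enuc=\sum_{a<b}\frac{Z_aZ_b}{|R_a-R_b|}.
\end{align}
Let $E(n)$ be the bottom of its spectrum on antisymmetric functions of space and spin. We will use
\begin{align}\label{eq:elem}
E(n+1)\le E(n),\qquad E(\eta)\le C\eta,\qquad \Enuc\le C\eta^{5/3}.
\end{align}
The first holds because an electron can be placed far away. For the second, put $Z_a$ electrons in a rotationally averaged state in the ball of radius $d/2$ about each $R_a$. By Newton's theorem these atoms do not interact. The third follows from the separation of the nuclei.

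\subsection{Positivity ansatz and the lower bound}

An orbital basis is any finite-dimensional subspace $\B\subset H^1(\R^3;\mathbb{C}^2)$ of dimension at least $\eta$. Let $H_\B$ be the second-quantized Hamiltonian in this basis and $\EFCI\ge E(\eta)$ its lowest $\eta$-electron eigenvalue. With $r=\hat N-\eta$, the level-$p$ weighted SOS bound of Ref.~\cite{RLD} is
\begin{align}\label{eq:Ep}
E_p=\sup\Big\{E:\ H_\B-E=\sum_\alpha O_\alpha^\dagger O_\alpha+fr+rf^\dagger,\quad \deg O_\alpha\le p,\ \ \deg f\le 2p-2\Big\}.
\end{align}

\begin{theorem}\label{thm:main}
There is a constant $C=C(Z,d)$ such that, for every molecule as above, every basis $\B$, and every $p\ge2$,
\begin{align}\label{eq:main}
E(\eta)-C\eta\,p^{-1/11}\ \le\ E_p\ \le\ \EFCI .
\end{align}
If $p<\eta$, a constant multiplier $f$ suffices. That is, there are a real number $\mu$ and generators of degree at most $p$ such that, on the whole Fock space of $\B$,
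\begin{align}\label{eq:global}
H_\B-\mu(\hat N-\eta)-\big[E(\eta)-C\eta\,p^{-1/11}\big]=\sum_\alpha O_\alpha^\dagger O_\alpha .
\end{align}
\end{theorem}

In particular the SOS gap obeys
\begin{align}\label{eq:gap}
0\le \EFCI-E_p\le\big[\EFCI-E(\eta)\big]+C\eta\,p^{-1/11},
\end{align}
where the bracket is the basis-set error. Further symmetry constraints only raise $E_p$, so the lower bound holds for them too. Reference~\cite{RLD} notes that a weighted certificate cannot always be converted to a global one. Equation~\eqref{eq:global} shows that, once a chemical potential is allowed, the conversion loses at most the right side of Eq.~\eqref{eq:gap}.

\subsection{The primal program}

The upper bound in Eq.~\eqref{eq:main} follows by evaluating a certificate in the ground state. For the lower bound we pass to the primal program. The right sides in Eq.~\eqref{eq:Ep} form a convex cone in the space of Hermitian operators of degree at most $2p$. The identity is an interior point of this cone. Indeed, every Hermitian Majorana monomial in that space is $u_1^\dagger u_2$ with $u_1,u_2$ unitary of degree at most $p$, and $1\pm u_1^\dagger u_2=\frac12(u_1\pm u_2)^\dagger(u_1\pm u_2)$. A supporting hyperplane at $H_\B-E_p$ therefore gives a linear functional $L$ with
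\begin{align}\label{eq:primal}
L(1)=1,\qquad L(O^\dagger O)\ge0\quad(\deg O\le p),\qquad L(fr+rf^\dagger)=0,\qquad L(H_\B)=E_p .
\end{align}
After averaging over the phases $a\mapsto e^{i\vartheta}a$, we may assume that $L$ conserves particle number.

If $p\ge\eta$, the third condition makes the reduced density matrices (RDMs) of $L$ contractions of its $\eta$-particle RDM, which is positive semidefinite. Then $E_p=\EFCI$ and the theorem holds. From now on $p<\eta$. The only symmetry constraint we use is $L(\hat N)=\eta$. The argument thus applies equally to the program with constant $f$, which gives Eq.~\eqref{eq:global} after enlarging $C$. We may also assume $E_p\le E(\eta)$, since otherwise there is nothing to prove.

Let $\gamma$ and $\Gamma$ be the one- and two-particle RDMs of $L$, with entries $L(a^\dagger a)$ and $L(a^\dagger a^\dagger aa)$. We extend them by zero from $\B$ to $L^2(\R^3;\mathbb{C}^2)$. Rank-2 positivity gives, for every bounded Hermitian $b$,
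\begin{align}\label{eq:DG}
0\le\gamma\le1,\qquad \Gamma\ge0,\qquad \Tr[(b\otimes b)\Gamma]+\Tr(b^2\gamma)\ge(\Tr b\gamma)^2 .
\end{align}
The last inequality is the G condition for $\Pi b\Pi$, where $\Pi$ projects onto $\B$, combined with $(\Pi b\Pi)^2\le\Pi b^2\Pi$.

\subsection{Consequences of the rank-2 algebra}

Let $\rho(x)$ and $P(x,y)$ be the spin-summed diagonals of $\gamma$ and $\Gamma$. We call a pair $(\rho,P)$ of non-negative integrable functions, with $P$ symmetric, \emph{admissible} if
\begin{align}\label{eq:cov}
\Cov(g):=\iint\overline{g(x)}g(y)\big[P(x,y)-\rho(x)\rho(y)\big]\,dx\,dy+\int|g|^2\rho\ \ge0
\end{align}
for all bounded $g$. By Eq.~\eqref{eq:DG} the pair of $L$ is admissible, as is the pair of any true state. Three operations produce further admissible pairs:
\begin{enumerate}
\item replacing $(\gamma,\Gamma)$ by $(A\gamma A^\dagger,A^{\otimes2}\Gamma A^{\dagger\otimes2})$ with $\|A\|\le1$, since $(A^\dagger bA)^2\le A^\dagger b^2A$;
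\item convolving each variable with a probability density $\Phi$, since $|\Phi*g|^2\le\Phi*|g|^2$;
\item multiplying by $\chi^2$ in each variable, where $0\le\chi\le1$, since $\chi^4\le\chi^2$.
\end{enumerate}
For an even kernel $k$, define the pair, Hartree, and indirect energies
\begin{align}
V_k[P]=\tfrac12\iint k(x-y)P(x,y),\qquad J_k[\rho]=\tfrac12\iint k(x-y)\rho(x)\rho(y),\qquad I_k=V_k-J_k .
\end{align}
With $T[\gamma]=\frac12\Tr(-\nabla^2\gamma)$, the objective $L(H_\B)$ equals
\begin{align}
\mathcal{E}[\gamma,P]=T[\gamma]-\int v\rho+V_w[P]+\Enuc .
\end{align}
If $k$ is continuous and positive definite, then $\hat k\ge0$ and every admissible pair satisfies
\begin{align}\label{eq:pd}
2I_k+k(0)\int\rho=\int\hat k(q)\,\Cov(e^{iq\cdot x})\,\frac{dq}{(2\pi)^3}\ \ge0 .
\end{align}
Following Ref.~\cite{CLY}, we split $w=Y+F$ with $Y(x)=e^{-|x|}/|x|$. Then $F(0)=1$ and $\hat F(q)=4\pi/(|q|^2+|q|^4)$. In Appendix~\ref{app:rank2} we check that the following standard inequalities need only admissibility and $\gamma\ge0$. With $n=\int\rho$,
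\begin{align}
I_w,\ I_Y&\ge-C\int\rho^{4/3},\label{eq:LO}\\
\sum_a\int_{|x-R_a|<d/2}\frac{\rho(x)}{|x-R_a|^2}\,dx&\le C\big(T[\gamma]+n\big),\label{eq:hardy}\\
\mathcal{E}[\gamma,P]&\ge\tfrac12T[\gamma]+V_Y[P]-C(n+M).\label{eq:stab}
\end{align}
The last one holds for arbitrary real nuclear charges in $[0,Z]$. Since $E_p\le E(\eta)\le C\eta$ and $M\le\eta$, it gives
\begin{align}\label{eq:apriori}
E_p\ge-C\eta,\qquad T[\gamma]+V_Y[P]\le C\eta .
\end{align}
This proves the theorem for $p$ below any fixed constant.

\section{Rounding the v2RDM primal solution to a quantum state}\label{sec:round}

We use a cell size $\ell$, a smoothing length $s$, and a grid spacing $h$, defined by
\begin{align}
p=C_0\ell^{11},\qquad s=\ell^{-13/5},\qquad h=\ell^{-8/3}.
\end{align}
Here $C_0\ge1$ is an absolute constant fixed in Appendix~\ref{app:smooth}. We may assume that $p$ is large enough for $\ell\ge1$ and $2s<d/2$.

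\subsection{Smoothing}

Appendix~\ref{app:smooth} constructs a random unitary $W\psi(x)=e^{iq\cdot x}\psi(x-t)$ and a random number $\xi$ with $|\xi|\le1$. Together with the contraction $A=\E[\xi W]$, they have the following properties.
\begin{enumerate}
\item[(S1)] The shift $t$ has a radial density $\Phi$ supported in $|t|\le2s$. Also $\E q=0$ and $\E|q|^2\le C/\ell$.
\item[(S2)] $1-A^\dagger A\le Cs^2(1-\nabla^2)$.
\item[(S3)] If a bounded function $\chi$ has support of diameter at most $4\ell$, then $\chi A$ has rank at most $p/2$.
\end{enumerate}
Set $\gamma'=\E[W\gamma W^\dagger]$, whose density is $\rho'=\Phi*\rho$, and $P'=(\Phi\otimes\Phi)*P$. Let $(\rho^A,P^A)$ be the diagonals of $A\gamma A^\dagger$ and $A^{\otimes2}\Gamma A^{\dagger\otimes2}$. Both $(\rho',P')$ and $(\rho^A,P^A)$ are admissible.

For any $X\ge0$, convexity of the squared norm gives $\|X^{1/2}A^\dagger\psi\|^2\le\E\|X^{1/2}W^\dagger\psi\|^2$. Hence $AXA^\dagger\le\E[WXW^\dagger]$. We apply this to $\gamma$, to $1-\gamma$, and, with two independent copies of $(\xi,W)$, to $\Gamma$. The result is
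\begin{align}\label{eq:dom}
0\le\gamma'-A\gamma A^\dagger\le1-AA^\dagger,\qquad \rho^A\le\rho',\qquad P^A\le P' .
\end{align}
By (S2) and Eq.~\eqref{eq:apriori}, the charge removed by $A$ is
\begin{align}\label{eq:loss}
\int(\rho'-\rho^A)=\Tr[(1-A^\dagger A)\gamma]\le Cs^2\eta .
\end{align}

Smoothing costs little energy. By (S1), $T[\gamma']\le T[\gamma]+C\eta/\ell$. Newton's theorem gives $0\le\Phi*w\le w$, with $\Phi*w=w$ for $|x|>2s$. It follows that $V_w[P']\le V_w[P]$ and that $w-\Phi*w\le2s|x|^{-2}\mathbf{1}_{|x|\le2s}$. Equation~\eqref{eq:hardy} then gives $\int v(\rho-\rho')\le Cs\eta$. Altogether,
\begin{align}\label{eq:Eprime}
\mathcal{E}[\gamma',P']\le E_p+C\eta/\ell .
\end{align}

We also need the bound
\begin{align}\label{eq:apriori2}
\int\rho'^{5/3}+V_Y[P']+J_Y[\rho']\le C\eta .
\end{align}
For the first term, use $\|\rho'\|_{5/3}\le\|\rho\|_{5/3}$ and the Lieb--Thirring inequality $\int\rho^{5/3}\le CT[\gamma]$, which holds for $0\le\gamma\le1$~\cite{LT}. For the second, the average of $Y$ over a sphere of radius $u$ about $x$ is at most $Y(x)\sinh(u)/u$, so $\Phi*Y\le CY$. For the third, Eq.~\eqref{eq:LO} gives $J_Y[\rho']\le V_Y[P']+C\int\rho'^{4/3}$, and $\int\rho'^{4/3}\le(\eta\int\rho'^{5/3})^{1/2}$.

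\subsection{Decoupling the cells}

Tile $\R^3$ by cubes of side $\ell$ and cut each cube in the same way into six tetrahedra. Call the tetrahedra $\Omega_c$. Fix a smooth radial $j_0\ge0$ supported in the unit ball with $\int j_0^2=1$, and set
\begin{align}
\chi_c=(\mathbf{1}_{\Omega_c}*j_0^2)^{1/2},\qquad\sum_c\chi_c^2=1 .
\end{align}
Multiplying $(\rho',P')$ and $(\rho^A,P^A)$ by $\chi_c^2$ in each variable gives two admissible pairs. Let $I_c'$ and $I_c^A$ be their indirect Coulomb energies. Appendix~\ref{app:cells} shows that the tiling can be translated and rotated so that
\begin{align}\label{eq:GS}
\tfrac12\int\rho'\sum_c|\nabla\chi_c|^2+\sum_cI_c'\ \le\ I_w[\rho',P']+C\eta/\ell .
\end{align}
We fix such a tiling and claim that
\begin{align}\label{eq:cellcmp}
\sum_c\min(I_c^A,0)\le\sum_cI_c'+C\eta/\ell .
\end{align}

To prove this, let $\rho_c=\chi_c^2\rho'$ and $\tau_c=\int\rho_c^{5/3}+J_Y[\rho_c]$. Equation~\eqref{eq:apriori2} gives $\sum_c\tau_c\le C\eta$. Let $n_i$ be the charges of $\rho_c$ in the cubes of a unit grid. At most $C\ell^3$ of them are nonzero, and $\sum_in_i^2\le CJ_Y[\rho_c]\le C\tau_c$.

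Suppose first that $\tau_c>\ell^7$. By Cauchy--Schwarz, $\int\rho_c\le C\ell^{3/2}\tau_c^{1/2}$. Equation~\eqref{eq:LO} then yields
\begin{align}\label{eq:dense}
-I_c'\le C\Big(\int\rho_c\Big)^{1/2}\Big(\int\rho_c^{5/3}\Big)^{1/2}\le C\ell^{3/4}\tau_c^{3/4}\le C\tau_c/\ell .
\end{align}
Suppose instead that $\tau_c\le\ell^7$. We bound the potential $w*\rho_c$ by H\"older's inequality at distances below $4$, and by Cauchy--Schwarz over the cubes at larger distances. Inverse squared distances to $C\ell^3$ such cubes sum to at most $C\ell$. Therefore
\begin{align}
\|w*\rho_c\|_\infty\le C\tau_c^{3/5}+C\ell^{1/2}\tau_c^{1/2}\le C\ell^{21/5}.
\end{align}
Using $P^A\le P'$ and $\rho^A\le\rho'$, we obtain
\begin{align}\label{eq:dilute}
I_c^A-I_c'\le J_w[\rho_c]-J_w[\chi_c^2\rho^A]\le C\ell^{21/5}\int\chi_c^2(\rho'-\rho^A).
\end{align}
Now sum Eqs.~\eqref{eq:dense} and~\eqref{eq:dilute} over their respective cells. Equation~\eqref{eq:loss} and $\ell^{21/5}s^2=1/\ell$ give Eq.~\eqref{eq:cellcmp}.

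\subsection{Assembling the state}

Let $S_c\subset\B$ be the range of $\Pi A^\dagger\chi_c$. By (S3) its dimension is at most $p/2$. Every operator on the Fock space of $S_c$ is then a polynomial of degree at most $p$. By Eq.~\eqref{eq:primal}, the restriction of $L$ to these operators is a true number-conserving state $\sigma_c$. This is the only use of generators of degree greater than two.

Let $B_c$ be the restriction of $\chi_cA$ to $S_c$. The operator $\chi_cA$ vanishes on the orthogonal complement of $S_c$ in $\B$. Conjugating the RDMs of $\sigma_c$ by $B_c$ therefore gives
\begin{align}
\beta_c=\chi_cA\gamma A^\dagger\chi_c,\qquad \Gamma_c=(\chi_cA)^{\otimes2}\,\Gamma\,(A^\dagger\chi_c)^{\otimes2}.
\end{align}
We keep the cells in $\K=\{c:I_c^A\le0\}$ and supply the missing charge through
\begin{align}
\beta_e=\sum_{c\in\K}\chi_c(\gamma'-A\gamma A^\dagger)\chi_c+\sum_{c\notin\K}\chi_c\gamma'\chi_c .
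\end{align}
Equation~\eqref{eq:dom} shows that the Pauli principle leaves room for this charge:
\begin{align}
0\le\beta_e\le1-\sum_{c\in\K}\chi_cAA^\dagger\chi_c\le1-\sum_{c\in\K}B_cB_c^\dagger=:B_e^2,\qquad B_e\ge0 .
\end{align}
Thus $\beta_e=B_e\gamma_eB_e$ for some $0\le\gamma_e\le1$. Let $\sigma_e$ be the number-conserving quasi-free state with 1RDM $\gamma_e$ on an auxiliary copy of $L^2(\R^3;\mathbb{C}^2)$.

Take the fermionic product of $\sigma_e$ and the $\sigma_c$, $c\in\K$, each on its own copy of its orbital space. The operators
\begin{align}
a(\psi)=a_e(B_e\psi)+\sum_{c\in\K}a_c(B_c^\dagger\psi)
\end{align}
obey the canonical anticommutation relations, because $B_e^2+\sum_{c\in\K}B_cB_c^\dagger=1$. Their expectation values define a number-conserving state $\sigma$ with 1RDM
\begin{align}\label{eq:gsigma}
\gamma_\sigma=\beta_e+\sum_{c\in\K}\beta_c=\sum_c\chi_c\gamma'\chi_c .
\end{align}
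Its density is exactly $\rho'$ and its mean particle number is $\eta$. A state with finite mean particle number is given by a density matrix on Fock space~\cite[Sec.~5.2.3]{BR}.

Let $\mathsf{X}$ exchange two particles. The product structure, and Wick's rule for $\sigma_e$, give
\begin{align}\label{eq:Gsigma}
\Gamma_\sigma-\gamma_\sigma\otimes\gamma_\sigma=\sum_{c\in\K}\big(\Gamma_c-\beta_c\otimes\beta_c\big)-\mathsf{X}\Big(\beta_e\otimes\beta_e+\sum_{c\ne c'}\beta_c\otimes\beta_{c'}\Big),
\end{align}
where the last sum runs over $\K\cup\{e\}$. For real $g$ and $\beta,\beta'\ge0$ we have $\Tr[(g\otimes g)\mathsf{X}(\beta\otimes\beta')]=\Tr(g\beta g\beta')\ge0$. The Coulomb kernel is a positive mixture of products $g\otimes g$, by Eq.~\eqref{eq:gauss} below. The exchange terms therefore lower the energy, and
\begin{align}
I_w[\rho',P_\sigma]\le\sum_{c\in\K}I_c^A=\sum_c\min(I_c^A,0).
\end{align}
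The localization identity $\sum_c\chi_c(-\nabla^2)\chi_c=-\nabla^2+\sum_c|\nabla\chi_c|^2$ gives the kinetic energy of Eq.~\eqref{eq:gsigma}. Applying Eqs.~\eqref{eq:cellcmp}, \eqref{eq:GS}, and~\eqref{eq:Eprime} in turn, we find
\begin{align}
\langle H\rangle_\sigma&\le T[\gamma']-\int v\rho'+J_w[\rho']+\Enuc+\tfrac12\int\rho'\sum_c|\nabla\chi_c|^2+\sum_c\min(I_c^A,0)\nonumber\\
&\le\mathcal{E}[\gamma',P']+C\eta/\ell\ \le\ E_p+C\eta/\ell .\label{eq:rounded}
\end{align}

\subsection{Fixing the particle number}

The state $\sigma$ is a mixture of particle sectors. In Appendix~\ref{app:number} we prove
\begin{align}
\langle(\hat N-\eta)^2\rangle_\sigma&\le C\ell\eta,\label{eq:var}\\
E(\eta)&\le E(n)+C\eta^{1/3}|n-\eta|+C\eta^{-1/3}(n-\eta)^2\qquad(n\ge0).\label{eq:remove}
\end{align}
Averaging Eq.~\eqref{eq:remove} over the particle-number distribution of $\sigma$ gives
\begin{align}
E(\eta)\le\langle H\rangle_\sigma+C\ell^{1/2}\eta^{5/6}+C\ell\eta^{2/3}.
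\end{align}
Since $\eta>p\ge\ell^9$, both error terms are at most $C\eta/\ell$. With Eq.~\eqref{eq:rounded} we conclude that $E(\eta)\le E_p+C\eta/\ell$. As $\ell=(p/C_0)^{1/11}$, this proves Theorem~\ref{thm:main}.

\section{Limiting Examples}\label{sec:examples}

\subsection{Spin-free algebra}

At $p=2$, Theorem~\ref{thm:main} already gives a lower bound that is uniform in the basis. We show that the spin-free program of Ref.~\cite{RLD} has no such bound, even with its particle-number multipliers. For the unweighted program this can also be deduced from the reformulation in Ref.~\cite{Bao}.

Let $\phi_1,\phi_2,\dots\in H^1$ be a real, complete orthonormal basis of $L^2(\R^3)$, and use the first $N\ge\eta$ functions with both spins. For a matrix $b$, write $\hat E(b)=\sum_{ij\sigma}b_{ij}a_{i\sigma}^\dagger a_{j\sigma}$. In the spin-free program, each generator is linear in annihilation operators, linear in creation operators, or of the form $c+\hat E(b)$. The multiplier $f$ has the last form. We claim that the optimal value satisfies
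\begin{align}\label{eq:SF}
E_{\mathrm{SF}}\to-\infty\qquad(N\to\infty)
\end{align}
for every molecule.

Let $D$ project onto the first $\eta$ spatial orbitals. Let $b_+$ and $b_-$ be the traceless symmetric part and the antisymmetric part of $b$. For $\varepsilon>0$ define $L(1)=1$, $L(a_{i\sigma}^\dagger a_{j\tau})=\frac12\delta_{\sigma\tau}D_{ij}$, and
\begin{align}
L\big(\hat E(b)\hat E(b')\big)=\Tr(bD)\Tr(b'D)+\tfrac12\Tr([b,b']D)+\varepsilon\Tr(b_+b'_+)+\varepsilon^{-1}\Tr(b_-b'_-).
\end{align}
The two-body part of $\hat E(b)\hat E(b')$ is $b\otimes b'+b'\otimes b$, and the two-electron singlets and triplets together carry all of $\mathbb{C}^N\otimes\mathbb{C}^N$. So the only linear relations involving these products are $[\hat E(b),\hat E(b')]=\hat E([b,b'])$. The formula respects them, and $L$ is well defined.

Taking $b'=1$ shows that $L$ annihilates the multiplier terms. Because $D$ is symmetric with norm one, $\frac12|\Tr([b^\dagger,b]D)|\le2\|b_+\|_2\|b_-\|_2\le\varepsilon\|b_+\|_2^2+\varepsilon^{-1}\|b_-\|_2^2$. Hence $L$ is non-negative on all allowed squares, and $E_{\mathrm{SF}}\le L(H_\B)$. In chemists' ordering, the two-electron term involves only symmetric matrices $b$. Letting $\varepsilon\to0$ therefore gives
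\begin{align}
E_{\mathrm{SF}}\le\Enuc+\sum_{i\le\eta}\langle\phi_i|-\tfrac12\nabla^2-v|\phi_i\rangle+\tfrac12\sum_{i,j\le\eta}(ii|jj)-\tfrac12\sum_{i\le\eta}\sum_{k\le N}(ik|ki).
\end{align}
Only the last term depends on $N$. Since $(ik|ki)=(2\pi^2)^{-1}\int|\langle\phi_k|e^{iq\cdot x}|\phi_i\rangle|^2|q|^{-2}dq$, Parseval's identity shows that the sum over $k$ increases to $(2\pi^2)^{-1}\int|q|^{-2}dq=\infty$. This proves Eq.~\eqref{eq:SF}.

\subsection{A frustrated orbital basis}

The basis-set error cannot be dropped from Eq.~\eqref{eq:gap}. We show that there is $c_1>0$, and there are arbitrarily large hydrogen systems with $d\ge1$ and bases $\B$, for which
\begin{align}\label{eq:hard}
\EFCI-E_p\ge c_1\eta\qquad\text{for all }2\le p\le c_1\eta .
\end{align}

We use the theorem of Grigoriev and Schoenebeck~\cite{Grig,Scho} in the following form. There are constants $c_2>0$ and $K$ such that, for infinitely many $\eta$, some system of $\eta$ three-bit parity equations has these properties. Each bit occurs in at most $K$ equations. Every assignment violates at least $\eta/4$ equations. There is a normalized linear functional $\tilde\E$ on functions of the bits of degree at most $c_2\eta$ that is non-negative on squares and vanishes on multiples of each equation. The bound on occurrences is obtained from a random instance by deleting the small fraction of equations that contain a frequently used bit.

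Form the usual conflict graph~\cite{FGLSS}. It has a vertex for each equation and each of its four satisfying assignments, and an edge whenever two vertices disagree on a bit. Its degree is at most $k=12K$. A set of $\eta$ vertices that spans $m$ edges contains an independent set of size $\eta-m$, which gives an assignment satisfying $\eta-m$ equations. Hence $m\ge\eta/4$.

To vertex $i$ assign the spin-up orbital $k^{-1/2}\sum_{l=1}^k\psi(x-x_{il})$, where $\psi$ is a normalized smooth radial function supported in the unit ball. For each edge, place one previously unused center of each endpoint at distance $2$ from the other. Make all other distances among the centers and the $\eta$ protons at least $R$. The orbitals do not overlap, so $H_\B$ is diagonal in the occupation numbers:
\begin{align}
H_\B=t_0\hat N+\frac1{2k^2}\sum_{\text{edges }ij}n_in_j+H_R,\qquad t_0=\tfrac12\int|\nabla\psi|^2 .
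\end{align}
Here $H_R$ is quadratic in the $n_i$, with coefficients that vanish as $R\to\infty$. Thus $\EFCI\ge t_0\eta+\eta/(8k^2)-o_R(1)$.

Define $L(X)$ by taking the diagonal part of $X$, replacing each $n_i$ by the cubic indicator function of its assignment, and applying $\tilde\E$. Any generator can be written as $O=\sum_{I\cap J=\emptyset}a_I^\dagger a_J\,Q_{IJ}(n)$. The diagonal part of $O^\dagger O$ is then $\sum_{I,J}|Q_{IJ}\prod_{i\in I}(1-n_i)\prod_{j\in J}n_j|^2$, so $L(O^\dagger O)\ge0$ when $6p\le c_2\eta$. Under the substitution, $\hat N-\eta$ becomes minus the number of violated equations, so $L$ annihilates the multiplier terms. Each edge term becomes zero. Hence $E_p\le t_0\eta+o_R(1)$, which proves Eq.~\eqref{eq:hard}.

\section{Conclusion}

We have shown that the weighted SOS hierarchy, and with it the $p$-positivity hierarchy, converges for molecules at a rate independent of the number of atoms and of the orbital basis. Generators of degree $O(\epsilon^{-11})$ give an SOS gap of at most $\epsilon$ per electron beyond the basis-set error. The proof also separates the roles of the generators. Rank-2 positivity controls the Coulomb singularity and the long-range correlations, and higher degrees are needed only on the orbitals attached to a single cell.

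The result is asymptotic. We have not computed the constant, it gives no useful numerical estimate at the levels used in practice, and we do not claim that the exponent $1/11$ is optimal. The certificate is obtained by duality, and its block-encoding cost grows with $p$, so no reduction in gate count follows directly. Finding the optimal exponent, and finding certificates of this accuracy that are cheap to block encode, remain open.

\begin{thebibliography}{99}
\bibitem{Low} G.~H. Low \emph{et al.}, Fast quantum simulation of electronic structure by spectral amplification, arXiv:2502.15882.
\bibitem{King} R.~King \emph{et al.}, Quantum simulation with sum-of-squares spectral amplification, arXiv:2505.01528.
\bibitem{RLD} N.~C. Rubin, G.~H. Low, and A.~E. DePrince III, Near-frustration-free electronic structure Hamiltonian representations and lower bound certificates, arXiv:2602.05069.
\bibitem{HM} J.~W. Helton and S.~A. McCullough, Trans. Amer. Math. Soc. \textbf{356}, 3721 (2004).
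\bibitem{PNA} S.~Pironio, M.~Navascu\'es, and A.~Ac\'in, SIAM J. Optim. \textbf{20}, 2157 (2010).
\bibitem{ME} D.~A. Mazziotti and R.~M. Erdahl, Phys. Rev. A \textbf{63}, 042113 (2001).
\bibitem{NY} M.~Nakata and K.~Yasuda, Phys. Rev. A \textbf{80}, 042109 (2009).
\bibitem{NakataRep} M.~Nakata, The replication-energy limit of PQG reduced-density-matrix theory from a single-fragment semidefinite program, arXiv:2611.29835.
\bibitem{BKM} V.~Bach, H.~K. Kn\"orr, and E.~Menge, Fermion correlation inequalities derived from G- and P-conditions, arXiv:1203.3086.
\bibitem{NakataUEG} M.~Nakata, High-density asymptotics of the variational two-electron reduced-density-matrix method with PQG and $T_2'$ conditions, arXiv:2612.42590.
\bibitem{Dut} A.~Dutkiewicz \emph{et al.}, Spectral amplification for ground-state energy estimation of electronic structure in first quantization, arXiv:2607.15358.
\bibitem{Bao} Y.~Bao, Y.~Wu, D.~Ge, and Y.~Ye, A new computational model for the spin-free sum-of-squares energy bounds of electronic Hamiltonian, arXiv:2611.14319.
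\bibitem{KLM} I.~Klep, N.~Leijenhorst, and V.~Magron, Quantitative semidefinite certificates for ground-state energies of Pauli Hamiltonians, arXiv:2605.29959.
\bibitem{ABRB} A.~Almasi, D.~Bug\'ar, C.~Rouz\'e, and P.~Brown, Convergence rates of sum-of-Hermitian-squares hierarchies for the Pauli algebra, arXiv:2606.04940.
\bibitem{Anderson} P.~W. Anderson, Phys. Rev. \textbf{83}, 1260 (1951).
\bibitem{LinLindsey} L.~Lin and M.~Lindsey, Commun. Pure Appl. Math. \textbf{75}, 2033 (2022).
\bibitem{GS} G.~M. Graf and D.~Schenker, Commun. Math. Phys. \textbf{174}, 215 (1995).
\bibitem{LLS} M.~Lewin, E.~H. Lieb, and R.~Seiringer, The local density approximation in density functional theory, arXiv:1903.04046.
\bibitem{Evans} D.~E. Evans, Commun. Math. Phys. \textbf{70}, 53 (1979).
\bibitem{CLY} J.~G. Conlon, E.~H. Lieb, and H.-T. Yau, Commun. Math. Phys. \textbf{116}, 417 (1988).
\bibitem{LT} E.~H. Lieb and W.~E. Thirring, Phys. Rev. Lett. \textbf{35}, 687 (1975).
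\bibitem{BR} O.~Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed. (Springer, 1997).
\bibitem{Grig} D.~Grigoriev, Theor. Comput. Sci. \textbf{259}, 613 (2001).
\bibitem{Scho} G.~Schoenebeck, Linear level Lasserre lower bounds for certain $k$-CSPs, in \emph{Proc. 49th FOCS} (2008), p.~593.
\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy, J. ACM \textbf{43}, 268 (1996).
\bibitem{LO} E.~H. Lieb and S.~Oxford, Int. J. Quantum Chem. \textbf{19}, 427 (1981).
\bibitem{LSY} E.~H. Lieb, J.~P. Solovej, and J.~Yngvason, Phys. Rev. B \textbf{51}, 10646 (1995).
\end{thebibliography}

\appendix

\section{Rank-2 Lower Bound Proofs}\label{app:rank2}

Equation~\eqref{eq:LO} is the Lieb--Oxford inequality~\cite{LO} without its constant. We follow the maximal-function argument of Ref.~\cite{LSY}. For $\kappa\in\{0,1\}$ and an absolute constant $c>0$,
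\begin{align}\label{eq:gauss}
\frac{e^{-\kappa|x-y|}}{|x-y|}=c\int_0^\infty\frac{du}{u^5}\,e^{-\kappa^2u^2/4}\int dz\;g_{z,u}(x)\,g_{z,u}(y),\qquad g_{z,u}(x)=e^{-2|x-z|^2/u^2}.
\end{align}
Put $g=g_{z,u}$ and $m=\int g\rho$. The quantity $\iint(g\otimes g)(P-\rho\otimes\rho)$ is at least $-m^2$ because $P\ge0$. It is at least $-m$ by Eq.~\eqref{eq:cov} and $g^2\le g$. Moreover $m\le Cu^3\rho^*(z)$, where $\rho^*$ is the Hardy--Littlewood maximal function. Splitting the integral at $u=\rho^*(z)^{-1/3}$ gives
\begin{align}
\int_0^\infty u^{-5}\min(m,m^2)\,du\le C\rho^*(z)^{4/3}.
\end{align}
Integrating over $z$ and using $\|\rho^*\|_{4/3}\le C\|\rho\|_{4/3}$ proves Eq.~\eqref{eq:LO}.

On a ball of radius $d/2$ about $R_a$, Hardy's inequality reads $\int|\psi|^2|x-R_a|^{-2}\le C\int(|\nabla\psi|^2+|\psi|^2)$. These balls are disjoint. Summing over them and over the spectral decomposition of $\gamma$ gives Eq.~\eqref{eq:hardy}.

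For Eq.~\eqref{eq:stab}, let $\nu=\sum_aZ_a\delta_{R_a}$. Inserting $w=Y+F$ gives
\begin{align}
\mathcal{E}=T+V_Y-\int\rho\,(Y*\nu)+\sum_{a<b}Z_aZ_bY(R_a-R_b)+J_F[\rho-\nu]+I_F-\tfrac12\sum_aZ_a^2 .
\end{align}
The fourth and fifth terms are non-negative, and $I_F\ge-n/2$ by Eq.~\eqref{eq:pd}. The separation of the nuclei gives $Y*\nu\le C+Z\sum_a|x-R_a|^{-1}\mathbf{1}_{|x-R_a|<d/2}$. Now use $|x|^{-1}\le\delta|x|^{-2}+(4\delta)^{-1}$ with $\delta$ small, together with Eq.~\eqref{eq:hardy}. This gives $\int\rho\,(Y*\nu)\le T/2+Cn$, and Eq.~\eqref{eq:stab} follows.

\section{Smoothing Operator Expressions}\label{app:smooth}

Fix a smooth radial probability density $\varphi_0$ supported in the unit ball, and let $\varphi(x)=s^{-3}\varphi_0(x/s)$. Let $A_0$ act trivially on spin, with kernel
\begin{align}\label{eq:A0}
A_0(x,y)=h^3\sum_{z\in h\mathbb{Z}^3}\varphi(x-z)\,\varphi(z-y).
\end{align}
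If the support of $\chi$ has diameter at most $4\ell$, only $O((\ell/h)^3)=O(\ell^{11})$ grid points contribute to $\chi A_0$. Each contributes rank two. We choose $C_0$ so that the total rank is at most $C_0\ell^{11}/2$. The operator $A$ will be a multiple of $A_0$, so (S3) holds.

Poisson summation turns Eq.~\eqref{eq:A0} into
\begin{align}
A_0\psi(x)=\sum_{q\in(2\pi/h)\mathbb{Z}^3}\int b_q(t)\,e^{iq\cdot x}\psi(x-t)\,dt,\qquad b_q(t)=\int\varphi(z)\varphi(t-z)e^{-iq\cdot z}dz .
\end{align}
Each $b_q$ is supported in $|t|\le2s$, and $b_0=\varphi*\varphi$ is a radial probability density. Let $\upsilon$ be the uniform probability density on $|t|\le2s$. For $q\ne0$, integrating by parts 100 times gives $|b_q|\le\epsilon_q\upsilon$ with $\epsilon_q=C(s|q|)^{-100}$. Since $h/s=\ell^{-1/15}$,
\begin{align}
\epsilon:=\sum_{q\ne0}\epsilon_q\le C\ell^{-20/3}\le Cs^2,\qquad\sum_{q\ne0}\epsilon_q|q|^2\le Ch^{-2}\ell^{-20/3}=C\ell^{-4/3}.
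\end{align}

Draw $(q,t)$ with weight $b_0(t)/(1+\epsilon)$ for $q=0$, and with weight $\epsilon_q\upsilon(t)/(1+\epsilon)$ for $q\ne0$. Set $\xi=1$ in the first case and $\xi=b_q(t)/(\epsilon_q\upsilon(t))$ in the second. Then $|\xi|\le1$ and $A=\E[\xi W]=A_0/(1+\epsilon)$. The law of $q$ is even, and $t$ has density $\Phi=(b_0+\epsilon\upsilon)/(1+\epsilon)$. This proves (S1).

Finally, let $K_0$ be convolution with $b_0$. Then $\|A-K_0\|\le2\epsilon$. Since $1-\cos(k\cdot t)\le2s^2|k|^2$ for $|t|\le2s$, we also have $1-K_0\le-2s^2\nabla^2$. From $(1-A)^\dagger(1-A)\ge0$ we obtain
\begin{align}
1-A^\dagger A\le2-A-A^\dagger\le-4s^2\nabla^2+4\epsilon ,
\end{align}
which is (S2).

\section{Cell Decoupling Proof}\label{app:cells}

Translate and rotate the tiling uniformly at random. It suffices to prove Eq.~\eqref{eq:GS} on average.

By Cauchy--Schwarz, $|\nabla\chi_c|^2\le\mathbf{1}_{\Omega_c}*|\nabla j_0|^2$. So $\sum_c|\nabla\chi_c|^2$ is bounded by a constant. It vanishes at points farther than $1$ from all faces, and a given point lies within distance $1$ of a face with probability at most $C/\ell$. The first term of Eq.~\eqref{eq:GS} thus has mean at most $C\eta/\ell$.

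For the second term we recall the argument of Graf and Schenker~\cite{GS}. Let $\theta(x-y)$ be the probability that $x$ and $y$ lie in the same tetrahedron. The function $\theta$ is radial, and it is positive definite because it is an average of autocorrelations. If $\Omega$ has barycentric coordinates $\lambda_0,\dots,\lambda_3$, then $\Omega\cap(\Omega+x)$ is a scaled copy of $\Omega$ with relative volume $\big(1-\sum_i(\nabla\lambda_i\cdot x)_+\big)_+^3$. Hence, as a function of the radius $u$, $\theta$ is an average of functions $(1-\kappa u)_+^3$ with $\kappa$ of order $1/\ell$. The Fourier transform of $(1-\theta)w$ is
\begin{align}
\frac{4\pi}{|q|^2}\int_0^\infty\big(-\theta'(u)\big)\cos(|q|u)\,du .
\end{align}
This is non-negative by P\'olya's criterion, since $-\theta'$ is convex and decreases to zero. So $(1-\theta)w$ is continuous and positive definite, with value $-\theta'(0)\le C/\ell$ at the origin.

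The mean of $\sum_c\chi_c^2(x)\chi_c^2(y)$ is $\tilde\theta(x-y)$, where $\tilde\theta=\theta*j*j$ and $j=j_0^2$. The difference $\theta-\tilde\theta$ has Fourier transform $\hat\theta\,(1-\hat j^2)\ge0$. It is therefore positive definite, and $|\theta-\tilde\theta|\le1-\tilde\theta(0)\le C/\ell$. For the pair $(\rho',P')$ we now write
\begin{align}
I_w-\E\sum_cI_c'=I_{(1-\theta)w}+I_{(\theta-\tilde\theta)F}+I_{(\theta-\tilde\theta)Y}.
\end{align}
The first two kernels are continuous and positive definite, with values at most $C/\ell$ at the origin. By Eq.~\eqref{eq:pd} they contribute at least $-C\eta/\ell$. The last term is at least $-(C/\ell)(V_Y[P']+J_Y[\rho'])$, which is at least $-C\eta/\ell$ by Eq.~\eqref{eq:apriori2}. This proves Eq.~\eqref{eq:GS}.

\section{Particle Number Proofs}\label{app:number}

We first prove Eq.~\eqref{eq:var}. For $c\in\K$, consider the admissible pair given by the diagonals of $(\beta_c,\Gamma_c)$. Let $\Cov_c$ be its form~\eqref{eq:cov} and $N_c=\Tr\beta_c$. The trace of Eq.~\eqref{eq:Gsigma} gives
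\begin{align}
\langle(\hat N-\eta)^2\rangle_\sigma\le\eta+\sum_{c\in\K}\Cov_c(1).
\end{align}
This pair has $I_F+I_Y=I_c^A\le0$, so $I_F\le J_Y[\chi_c^2\rho^A]\le\tau_c$. Let $\zeta$ be a smooth cutoff on the length scale $\ell$ that equals $1$ on the support of $\chi_c$. The square root of $\Cov_c$ is a seminorm. Expanding $\zeta$ in plane waves, and applying Cauchy--Schwarz and Eq.~\eqref{eq:pd}, we get
\begin{align}
\Cov_c(1)=\Cov_c(\zeta)\le(2I_F+N_c)\int\frac{|\hat\zeta(q)|^2}{\hat F(q)}\frac{dq}{(2\pi)^3}
=\frac{2I_F+N_c}{4\pi}\int\big(|\nabla\zeta|^2+|\nabla^2\zeta|^2\big)\le C\ell\,(\tau_c+N_c).
\end{align}
Summing over $c$ proves Eq.~\eqref{eq:var}.

For $n\le\eta$, Eq.~\eqref{eq:remove} follows from $E(\eta)\le E(n)$. For $n>\eta$, take an $n$-electron state with energy
\begin{align}
e=T-V_{\mathrm{en}}+V_{\mathrm{ee}}+\Enuc\le E(n)+1,
\end{align}
where $T$, $-V_{\mathrm{en}}$, and $V_{\mathrm{ee}}$ are its kinetic, nuclear attraction, and repulsion energies. Equations~\eqref{eq:elem} and~\eqref{eq:stab} give $|e|+T\le Cn$. Now apply Eq.~\eqref{eq:stab} to the same state with all nuclear charges multiplied by $1-a$, where $a=\eta^{-1/3}$. This gives $e-a(2\Enuc-V_{\mathrm{en}})+a^2\Enuc\ge-Cn$, and hence
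\begin{align}
2\Enuc-V_{\mathrm{en}}\le Cn/a+a\Enuc\le Cn\eta^{1/3}.
\end{align}
Trace out $n-\eta$ electrons, and put $t=\eta/n$ and $\delta=1-t$. The one-body terms are multiplied by $t$ and the repulsion by at most $t^2$. Therefore
\begin{align}
E(\eta)&\le t(T-V_{\mathrm{en}})+t^2V_{\mathrm{ee}}+\Enuc=t^2e+t\delta\,(T+2\Enuc-V_{\mathrm{en}})+\delta^2\Enuc\nonumber\\
&\le e+C\delta n\,\eta^{1/3}+C\delta^2\eta^{5/3}.
\end{align}
Since $\delta n=n-\eta\ge1$ and $\delta\le(n-\eta)/\eta$, this is Eq.~\eqref{eq:remove}.

\end{document}
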